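# Teaching your Dog to Read — A Quasi-Polylogarithmic Approximation of the Fréchet Distance in Almost Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Fréchet distance between two arbitrary polygonal curves with $n$ vertices in $\mathbb R^d$, for fixed $d$, can be approximated within a factor of $2^{O((\log\log n)^2)}$ in $n\cdot2^{O((\log\log n)^2)}$ expected time. The same holds for the discrete Fréchet distance. All factors previously published for this running time are polynomial in $n$. More generally, for every $\varepsilon\in[1/\log n,1/2]$ we obtain the factor $(\log n)^{O(\log(1/\varepsilon))}$ in expected time $n^{1+\varepsilon}(\log n)^{O(\log(1/\varepsilon))}$.

The algorithm does not explore the free space diagram. It builds a common alphabet for the two curves, writes one curve as a short word, and checks whether the other curve spells the same word.

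## 1. Introduction

Two curves are close in the Fréchet distance if a person on one and a dog on the other can both walk from start to end, never moving backwards, while joined by a short leash. Computing this distance takes roughly quadratic time [AG95], which is too slow for long curves.

One response is to restrict the input. For $c$-packed curves, near linear time approximations are known for the Fréchet distance [DHW12] and for the shortcut variant of Driemel and Har-Peled [DH13]. The latter work also shows that no restriction is needed if one of the two curves is simple. After near linear preprocessing, any subcurve can be compared with a segment in polylogarithmic time, and with a $k$-vertex curve in time roughly $k^2$.

**The task at hand.** We are given two curves, both long and both arbitrary, and we may spend little more than the time needed to read them. How well can their distance be estimated?

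**Informal restatement of the problem.** A *letter* is a test that can be applied to a subcurve and returns a cost. All subcurves that pass the test are close to each other. The test is also *stable*: if the two curves have distance at most one, then matched subcurves receive costs that differ by at most one.

Suppose the first curve splits into $\sqrt n$ pieces, each passing some test at cost zero. It is then enough to check that the second curve splits into pieces that pass the same tests at cost at most one. This is fast if only $\sqrt n$ positions, called *states*, can serve as breakpoints. Our goal is therefore a stable alphabet with few states.

**Challenge and ideas.** Every choice made on one curve may be borderline on the other. We therefore replace yes-or-no choices by graded ones, with costs in a range $\{0,\dots,\tau\}$. Building new choices on top of old ones shrinks the usable range by a polylogarithmic factor, and the approximation factor is the initial range. So we cannot afford the usual $\log n$ rounds of halving.

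We show that a single round can divide the number $N$ of states by almost $K$, in time about $NK^2$. The round has three ingredients.

- We collect frequent words into a dictionary by repeated doubling. The errors of the doubling steps add up rather than multiply.
- Where the dictionary fails, the failure is a stable and rare feature. A few of these features are used to cut the curves. The others distribute the resulting pieces among subproblems of half the size, each of which builds its own dictionary.
- Every stretch between two cuts is then spelled by few dictionary words, and we contract these spellings into new letters.

As $N$ drops we can afford a larger $K$, so $O(\log\log n)$ rounds suffice.

### Our results

(A) **Approximating the Fréchet distance.** For $\varepsilon\in[1/\log n,1/2]$, we approximate the continuous and the discrete Fréchet distance within a factor of $(\log n)^{O(\log(1/\varepsilon))}$. The expected time is $n^{1+\varepsilon}(\log n)^{O(\log(1/\varepsilon))}$, and the output is always correct. See Theorem 7.4.

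(B) **Stable alphabets.** We give a procedure that reduces the number of states of an alphabet at a polylogarithmic loss in its range. See Lemmas 4.5 and 5.2.

(C) **Removing long edges.** We reduce both distances to the discrete distance between sequences with unit steps in a simple auxiliary space. The reduction loses a constant factor, and its size does not depend on the edge lengths. See Section 7.

**Related work.** Under the Orthogonal Vectors Hypothesis, no strongly subquadratic algorithm achieves a fixed factor below 3 [Bri14, BOS19]. For general dimension, a factor $O(\alpha)$ is achievable in time roughly $n+n^2/\alpha$ for the continuous distance [HKOS23], and roughly $n+n^2/\alpha^2$ for the discrete one [CR18].

Cheng, Huang and Zhang [CHZ25] gave the first strongly subquadratic constant-factor approximation. It was improved in [LW26, HO26, Kat26]. In particular, the factor $3+\varepsilon$ is achievable in time roughly $n^{5/3}$ [HO26].

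The closest result to ours is due to Huang, Wang and Zhang [HWZ26]. For fixed $\varepsilon$, they achieve deterministic time $O(n^{1+\varepsilon})$ with the factor
$$\exp\big(\exp(O(\varepsilon^{-1}\log(2/\varepsilon)))\big).$$
For fixed $\varepsilon$ this is a constant, and so it is better than ours. However, the expression already exceeds $n$ at $\varepsilon=1/\log\log n$. Our factor remains quasi-polylogarithmic all the way down to $\varepsilon=1/\log n$. Their algorithm replaces pieces of one curve by pieces of the other and propagates reachability, which ours does not do.

**Previous work on the techniques.** The overall plan resembles locally consistent parsing of strings [SV94] and the embedding approach to edit distance [OR07, AO12]. Driemel and Silvestri [DS17] studied hashing of whole curves. The alternative between a frequent word and a rare feature is inspired by Indyk's near neighbor structure for $\ell_\infty$ [Ind01]. We use the exponential random shifts of Miller, Peng and Xu [MPX13], a crossing argument that is standard for free space diagrams [AG95], and a growing budget in the style of Fredman and Tarjan [FT87]. The continuous case relies on the segment query structure of [DH13].

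**Organization.** Section 2 sets up the tools, and Section 3 defines alphabets. Sections 4 and 5 describe the two halves of a round. Section 6 assembles the decision procedure. Section 7 handles general curves and states the main theorem. Section 8 lists open problems.

## 2. Preliminaries

**Notation.** The dimension $d$ is fixed. We work on the real RAM with the floor function and random real numbers. We assume that $n$ exceeds a suitable constant, since otherwise an exact algorithm can be used. We write $[x]_\tau=\min(\tau,\max(0,x))$.

### 2.1. Background and standard definitions

A *coupling* of two finite sequences is a sequence of index pairs that leads from the two first indices to the two last ones, where each step advances one or both indices by one. Its *width* is the largest distance between coupled points. The *discrete Fréchet distance* $d_D$ is the smallest width of a coupling. The *Fréchet distance* $d_F$ of two polygonal curves is defined in the same way, using continuous monotone matchings. Both satisfy the triangle inequality.

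Most of our work takes place in the space $\mathbb M=\mathbb R^d\times[0,\infty)$ with the pseudometric
$$D\big((p,h),(q,h')\big)=\min\big(\max(\|p-q\|,|h-h'|),\ h+h'\big).$$
This is a half-space whose boundary has been collapsed to a point. We call $h$ the *height*. A *walk* is a sequence in $\mathbb M$ whose consecutive points are at distance at most one.

### 2.2. Stable functions

Until Section 7, $P$ and $Q$ are walks. We duplicate the first and the last point of each, which does not change $d_D(P,Q)$.

A *position* is an index of $P$ or of $Q$. Let $n$ be the number of positions, and let $L=\lceil\log_2 n\rceil+1$. A *pair* $(u,v)$ consists of positions $u\le v$ of the same walk. The point at $u$ is $X(u)$, and the subsequence from $u$ to $v$ is $X[u,v]$. For a function $f$ on positions, $f[u,v]$ denotes its maximum over the closed interval between $u$ and $v$.

If $d_D(P,Q)\le1$, fix a coupling of width at most one, and write $u\sim u'$ for coupled positions. Because of the duplication, we may assume that the two first positions are coupled only to each other, and likewise the two last positions. The algorithm does not know this coupling.

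**Definition 2.1.** A function $f$ on positions is *stable* if $|f(u)-f(u')|\le1$ whenever $u\sim u'$. A function $a$ on pairs is *stable* if $|a(u,v)-a(u',v')|\le1$ for all pairs with $u\sim u'$ and $v\sim v'$. If $d_D(P,Q)>1$, every function is considered stable.

Let $a_1,\dots,a_j$ be functions on pairs. A *chain* for them from $u$ to $v$ is a sequence of pairs $(u_i,v_i)$ with $u_1=u$, $v_j=v$ and $u_{i+1}\in\{v_i,v_i+1\}$. Its *cost* is $\max_i a_i(u_i,v_i)$. The *product* $a_1\cdots a_j$ assigns to $(u,v)$ the least cost of such a chain in which $u_{i+1}=v_i$ for all $i$. We abbreviate $a(u)=\min_v a(u,v)$.

**Lemma 2.2.**

1. *Stability is preserved by minima, maxima, negation, adding a constant, rounding up, and the operation $(f,g)\mapsto(f-g)/2$.*
2. *If $f$ is stable on positions, then $f(u)$, $f(v)$ and $f[u,v]$ are stable on pairs.*
3. *If $a$ is stable on pairs, then its minimum or maximum over one endpoint is a stable function of the other endpoint.*
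4. *If $a_1,\dots,a_j$ are stable, then so are their product and the least cost of a chain for them.*

*Proof.* The first claim is immediate. For the others, note that if $(u,v)$ and $(u',v')$ are pairs with $u\sim u'$ and $v\sim v'$, then the fixed coupling restricts to a coupling of $[u,v]$ with $[u',v']$. This gives (2). If $u\sim u'$, then every position on one side of $u$ has a partner on the same side of $u'$, possibly $u'$ itself. This gives (3).

For (4), transport a chain along the restricted coupling. Send each $u_i$ to its first partner. For $i<j$, send $v_i$ to its first partner if $u_{i+1}=v_i$, and to its last partner otherwise. Send $v_j$ to $v'$. The result is a chain from $u'$ to $v'$ whose cost is larger by at most one, and shared endpoints remain shared. ∎

Every function called stable in Sections 3–6 is built by these rules. It is always *defined* on all positions or pairs, even when it is *computed* on only a few. The choice of a formula may depend on both walks and on random numbers, and this does not affect its stability.

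### 2.3. Monge relations and patterns

A set $R$ of pairs is *Monge* if
$$(u,v'),(u',v)\in R,\quad u\le u',\quad v\le v'\qquad\Longrightarrow\qquad(u,v),(u',v')\in R.$$
The relations $\{v=u\}$, $\{v\le u+1\}$ and $\{f[u,v]\le t\}$ are Monge. The property is preserved by intersection, and by restricting the allowed starts or ends.

For a start $u$ of $R$, let $\mathrm{lo}(u)$ and $\mathrm{hi}(u)$ be its first and last end. A *table* for $R$ lists the starts with these two values. It also contains a set $E$ such that the ends of each start $u$ are exactly $E\cap[\mathrm{lo}(u),\mathrm{hi}(u)]$.

**Lemma 2.3.** *Every Monge relation has a table, and $\mathrm{lo}$ and $\mathrm{hi}$ are nondecreasing. The composition of two Monge relations $R$ and $R'$ is Monge, and its table can be computed from theirs in near linear time.*

*Proof.* Monotonicity follows directly from the definition. Let $E$ be the set of all ends. Suppose that $(w,v)\in R$ and $\mathrm{lo}(u)\le v\le\mathrm{hi}(u)$. Apply the Monge property to $(w,v)$ and $(u,\mathrm{hi}(u))$ if $w\ge u$, and to $(w,v)$ and $(u,\mathrm{lo}(u))$ otherwise. In both cases $(u,v)\in R$.

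Next, consider paths $u\to y\to v'$ and $u'\to y'\to v$ in the composition, with $u\le u'$ and $v\le v'$. If $y\le y'$, use the Monge property of $R'$. Otherwise use that of $R$. In both cases $u$ reaches $v$, and $u'$ reaches $v'$.

Finally, let $Y$ be the set of starts of $R'$ that lie in $E_R$. The new value of $\mathrm{lo}(u)$ is $\mathrm{lo}_{R'}$ of the first element of $Y\cap[\mathrm{lo}_R(u),\mathrm{hi}_R(u)]$. The new value of $\mathrm{hi}(u)$ is $\mathrm{hi}_{R'}$ of the last element. By monotonicity, we may take
$$E=E_{R'}\cap\bigcup_{y\in Y}[\mathrm{lo}_{R'}(y),\mathrm{hi}_{R'}(y)].\tag{2.1}$$
∎

**Definition 2.4.** A *pattern of range $\tau$* is a stable function $a$ from pairs to $\{0,\dots,\tau\}$ such that $\{a\le t\}$ is Monge for every $t<\tau$. A pair with $a(u,v)<\tau$ is an *occurrence* of $a$, of cost $a(u,v)$. The pattern is *advancing* if all its occurrences have $u<v$. It is *$\rho$-sound* if there is a sequence $Z$ with $d_D(X[u,v],Z)\le\rho$ for all its occurrences.

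Products of patterns are patterns, and so are least chain costs. Both operations preserve $\rho$-soundness with the same $\rho$, since one can concatenate the sequences $Z$.

### 2.4. Building blocks for the algorithm

The next lemma is a variant of the exponential shift argument of [MPX13].

**Lemma 2.5.** *Let $\xi_1,\xi_2,\dots$ be independent exponential variables of rate $\lambda$. Consider a finite family of distinct $h$-element index sets $\sigma$, each with a fixed offset $q_\sigma$. Let the value of $\sigma$ be $q_\sigma-\sum_{i\in\sigma}\xi_i$. The expected number of sets whose value is within $\Delta$ of the minimum is at most $e^{\lambda\Delta h}$.*

*Proof.* Add $\Delta$ to each variable of $\sigma$. Any other set contains at most $h-1$ of these variables. So this shift maps the event that $\sigma$ is within $\Delta$ of the minimum into the event that $\sigma$ attains the minimum. The shift multiplies the density by $e^{-\lambda\Delta h}$. Ties have probability zero, so the probabilities of attaining the minimum sum to one. ∎

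**Data-Structure 2.6** ([DH13, Section 5]). *Let $\eta\in(0,1/2]$ and $\chi=\eta^{-d}\log(1/\eta)$. A polygonal curve with $n$ vertices can be preprocessed in $O(\chi^2n\log^2n)$ time for the following queries. Given a segment, and two points on the curve together with their edges, return a $(1+\eta)$-approximation of the Fréchet distance between the segment and the subcurve between the points. A query takes $O(\eta^{-2}\log n\log\log n)$ time.*

## 3. Alphabets

The algorithm starts with a range $\tau_0$, fixed in Section 6, with $L\le\tau_0\le n^{o(1)}$. The notation $\tilde O$ hides a factor $\tau_0^{O(1)}$, where the exponent depends only on $d$. All ranges and depths below are at most $\tau_0$.

**Definition 3.1.** An *alphabet* of range $\tau$ and depth $H$ with $N$ states consists of a stable function $\kappa$ from positions to $\{0,\dots,2\tau\}$, and two families of $\rho$-sound patterns of range $\tau$, called *letters* and *hops*. They satisfy the following conditions.

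- **(A1)** We have $\kappa=0$ at the first and last positions. At most $N$ positions have $\kappa<2\tau$. These are the *states*.
- **(A2)** If a letter occurs at $(u,v)$ with cost $t$, then $u<v$, $u$ is a state, and $\kappa(v)\le t$.
- **(A3)** If $u$ is not a last position and $\kappa(u)\le\tau$, then $a(u)=0$ for some letter $a$.
- **(A4)** If a letter occurs at $(u,v)$ with cost $t$, then some chain of at most $H$ hops leads from $u$ to $v$ with cost at most $t$, and its first hop is advancing.
- **(A5)** If a letter or a hop occurs at $(u,v)$ with cost $t$, and $y\in[u,v]$, then some chain of at most $H$ hops leads from $u$ to $y$ with cost at most $t$.

An alphabet is stored as follows.

- Each hop has an explicit table for each threshold. We denote the total size of these tables by $S$.
- Each state $u$ has a list of the letters $a$ with $a(u)<\tau$, together with these values. The lists have total length $\tilde O(N)$.
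- The tables of the letters are implicit. Given a letter, a threshold and a state, we can retrieve $\mathrm{lo}$ and $\mathrm{hi}$, and test membership in $E$, in $\tilde O(1)$ time.

The letters are the objects that we compute with. The hops record how the letters were made, and by (A5) they allow us to stop in the middle of a letter.

**Lemma 3.2.** *In $\tilde O(n)$ time one can build an alphabet of range $\tau_0$ and depth $1$, with $n$ states, $S=\tilde O(n)$ and $\rho=O(\tau_0)$.*

*Proof.* Write $\tau=\tau_0$. Cover $\mathbb M$ by the set of points of height at most $4\tau$, and by a grid of cubes of side $\tau$ above this height. Each set $C$ of the cover has diameter $O(\tau)$, and each point is within distance $3\tau$ of $O(1)$ sets. The function $\varphi_C(u)=\lceil D(X(u),C)\rceil$ is stable, and it changes by at most one between consecutive positions. Define
$$\mathrm{stay}_C(u,v)=\big[\varphi_C[u,v]-2\tau\big]_\tau,$$
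$$\mathrm{exit}_C(u,v)=\big[\max(\varphi_C(u),\ \varphi_C[u,v]-2\tau,\ 2\tau-\varphi_C(v))\big]_\tau .$$
In $\mathrm{exit}_C$, we omit the third term if $v$ is a last position, and we set the value to $\tau$ if $u$ is a last position.

Both families consist of $O(\tau)$-sound patterns. All of them are hops, the exit patterns are also the letters, and $\kappa\equiv0$.

An exit pattern is advancing, because an occurrence that does not end at a last position has $\varphi_C(u)<\tau<\varphi_C(v)$. This gives (A2) and (A4). For (A3), choose $C\ni X(u)$ and advance until $\varphi_C$ reaches $2\tau$ or the walk ends. For (A5), use $\mathrm{stay}_C(u,y)$. All tables are obtained by scanning the maximal runs of positions with $\varphi_C<3\tau$. ∎

## 4. Choosing fewer states

We are given an alphabet of range $\tau$ and depth $H$ with $N$ states, an integer $K\le N$, and a target range $\tau_1$. For a sufficiently large integer constant $c$, set
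$$s=c\,\tau_1L^2,\qquad B=3s(L+2),\qquad\theta_\ell=2B(\ell+1),\qquad\Theta=\theta_L+B .$$
In particular, $\theta_{-1}=0$. We assume that $\tau\ge\Theta+\tau_1$, which is $O(\tau_1L^4)$.

### 4.1. The construction

We build a tree of subproblems. A node at depth $r$ has the *cap* $\beta=B-3sr$ and two stable functions on positions.

- The *barrier* $b$ has values in $\{0,\dots,\beta\}$ and vanishes outside the states. The maximal intervals on which $b<\beta$ are the *cells*.
- The *membership cost* $\gamma$ has values in $\{0,\dots,\tau_1\}$ and is constant on each cell.

The *region* $U$ of the node is the set of states that lie in a cell with $\gamma<\tau_1$. Nodes with an empty region are discarded. At the root, $\gamma\equiv0$, and $b$ equals $B$ at the two last positions and zero elsewhere. Each node performs four steps.

**Step 1: The dictionary.** We build sets $\mathcal D_0,\dots,\mathcal D_L$ of *words*. The *candidates* of level $0$ are the letters with an occurrence that starts in $U$. The candidates of level $\ell\ge1$ are the products $\omega_1\omega_2$ with $\omega_1,\omega_2\in\mathcal D_{\ell-1}$.

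A candidate of level $\ell$ *covers* $x\in U$ if it has an occurrence that starts at $x$ and has cost at most $\theta_\ell-B$. For $\ell\ge1$, we also require this occurrence to end in the cell of $x$.

We scan the candidates of level $\ell$ in any order. A candidate is added to $\mathcal D_\ell$ if it covers at least $|U|/K$ states that are not yet covered by $\mathcal D_\ell$. Thus $|\mathcal D_\ell|\le K$. Let
$$\Delta_\ell(x)=\min_{\omega\in\mathcal D_\ell}\omega(x),$$
with the value $\tau$ if $\mathcal D_\ell$ is empty.

**Step 2: The features.** A *route* is a product of zero or more words of strictly decreasing levels, followed by one letter of $\mathcal D_0$. Cutting a word, a route, or a candidate of positive level after any of its letters yields a route. Indeed, the letters before the last one can be grouped according to the binary expansion of their number.

The *escape value* of a position $x$ is
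$$e(x)=\max\Big(b(x),\ \max_{\text{routes }w}\ \max_{v\ge x}\ \min\big(b[x,v],\ \Theta-w(x,v)\big)\Big).$$
The *strength* of a candidate $\omega$ of level $\ell$ at $x$ is
$$g_\omega(x)=\Big[\beta-\max\big(e(x),\ \omega(x)-\theta_{\ell-1},\ \theta_\ell-\Delta_\ell(x)\big)\Big]_\beta .$$
Informally, $\omega$ is strong at $x$ if it fits there, no word of its level fits there, and no barrier is within reach. These functions are stable, and $g_\omega$ vanishes outside the states.

**Step 3: The cuts.** We select some candidates as *cuts*. Let $G$ be the maximum of their strengths, or zero if there are none, and let $b'=\max(b,G)$. The maximal intervals on which $b'<\beta-2s$ are the *zones*.

A candidate $\omega$ *appears* in an interval if $g_\omega(x)\ge\beta-2s$ for some $x\in U$ in that interval. It is *popular* if the zones in which it appears contain more than $|U|/2$ states of $U$. We select $O(L^2)$ cuts so that no candidate is popular, as shown in Lemma 4.2.

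**Step 4: The children.** Let $\beta'=\beta-3s$. For each candidate $\omega$, define
$$p_\omega(u)=\Big[\min_x\ \max\big(\beta-s-g_\omega(x),\ b'[u,x]-\beta'\big)\Big]_s ,$$
where $x$ ranges over the walk of $u$. Draw independent exponential variables $\xi_\omega$ of rate $1/(2\tau_1L)$. If one of them exceeds $s/2$, the construction fails and is restarted. Set
$$m(u)=\min\Big(0,\ \min_\omega\big(p_\omega(u)-\xi_\omega\big)\Big),$$
$$\gamma_\omega(u)=\Big[\max\Big(\gamma(u),\ \Big\lceil\frac{p_\omega(u)-\xi_\omega-m(u)}{2}\Big\rceil\Big)\Big]_{\tau_1}.$$
The child of $\omega$ has the barrier $\min(b',\beta')$ and the membership cost $\gamma_\omega$. Both are stable. A cell of the child lies inside a cell of the parent, and every $p_\omega$ is constant on it. Hence $\gamma_\omega$ is constant on the cells of the child.

**The output.** Set $\kappa_1=0$ at the first and last positions. Elsewhere, set
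$$\kappa_1(y)=\min_{\text{nodes}}\big[\max(\gamma(y),\ s-G(y))\big]_{\tau_1}.$$
This function is stable. Replace each old hop $h$ by $[h-\Theta]_{\tau_1}$. For each node and each of its words $\omega$, add the hop
$$(u,v)\mapsto\big[\max(\omega(u,v)-\Theta,\ b[u,v]-s,\ \gamma(u))\big]_{\tau_1}.\tag{4.1}$$
All of these are $\rho$-sound patterns of range $\tau_1$.

### 4.2. Analysis

**Lemma 4.1.** *For every candidate $\omega$, fewer than $|U|/K$ states $x\in U$ have $g_\omega(x)>0$. Furthermore, if $e(x)<\beta$, then every occurrence of a candidate of positive level that starts at $x$ and has cost at most $\theta_L$ stays in the cell of $x$.*

*Proof.* We start with the second claim. If such an occurrence leaves the cell, cut it after the first letter that does so. This gives an occurrence $(x,v)$ of a route, with cost at most $\theta_L$ and $b[x,v]=\beta$. Since $\Theta-\theta_L=B\ge\beta$, we get $e(x)=\beta$.

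Now let $\omega$ have level $\ell$, and let $g_\omega(x)>0$. Then
$$e(x)<\beta,\qquad\omega(x)<\theta_{\ell-1}+B=\theta_\ell-B,\qquad\Delta_\ell(x)>\theta_\ell-B .$$
So $\omega$ covers $x$, and no word of $\mathcal D_\ell$ does. Hence $\omega$ was rejected during the scan, and $x$ is among the fewer than $|U|/K$ new states that it covered at that time. ∎

**Lemma 4.2.** *One can select $O(L^2)$ cuts so that no candidate is popular.*

*Proof.* Adding cuts only subdivides and shrinks the zones, so it never makes a candidate popular. Suppose that $M$ candidates are currently popular, and add $O(L)$ of them, chosen independently at random, as cuts.

There are at most $n^2$ intervals. So, with probability at least $1/2$, every interval in which at least $M/4$ of the $M$ candidates appear contains an appearance of a chosen one. Such an interval is not a zone afterwards. Thus each new zone has appearances of fewer than $M/4$ of the $M$ candidates. Summing over the states of $U$ shows that fewer than $M/2$ of them remain popular.

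If the number did not halve, we undo the choice and try again. There are polynomially many candidates, so $O(L)$ successful choices suffice. ∎

**Lemma 4.3.** *The region of a child is a subset of $U$ of size at most $|U|/2$. Hence the tree has depth at most $L$, and $\beta\ge6s$ at every node. Each state lies in $O(L)$ regions in expectation.*

*Proof.* Let $u$ be in the region of the child of $\omega$. Then $b(u)\le b'(u)<\beta'$ and $\gamma(u)<\tau_1$, so $u\in U$. Also,
$$p_\omega(u)-\xi_\omega<m(u)+2\tau_1 .\tag{4.2}$$
Since $m(u)\le0$ and $\xi_\omega\le s/2$, it follows that $p_\omega(u)<s$. So some $x$ has $g_\omega(x)>\beta-2s$ and $b'[u,x]<\beta-2s$. This $x$ is a state in the cell of $u$, and $\omega$ appears in the zone of $u$. As $\omega$ is not popular, the size bound follows.

By (4.2) and Lemma 2.5 with $h=1$, a state of $U$ lies in at most $e^{1/L}$ child regions in expectation. It therefore lies in at most $e$ regions of any given depth, in expectation. ∎

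The next lemma is the main step. Set $H_1=2H+4L$.

**Lemma 4.4.** *Suppose that $u$ is not a last position and $\kappa_1(u)<\tau_1$. Then a chain of at most $H_1$ output hops, of cost zero, leads from $u$ to a position $y$ with $\kappa_1(y)=0$. Its first hop is advancing.*

*Proof.* Either $u$ is a first position, or some candidate has positive strength at $u$. In both cases a letter occurs at some pair $(u,u_1)$ with cost at most $\Theta$. By (A4), at most $H$ shifted old hops lead from $u$ to $u_1$ at cost zero, and the first is advancing. By (A2), we have $\kappa(u_1)\le\tau$.

Let $y$ be the first position at or after $u_1$ with $\kappa_1(y)=0$. If $y=u_1$ we are done. Otherwise let $J=[u_1,y-1]$. Call a node *good* if $\gamma(u_1)=0$ and $b<s$ on $J$. The root is good.

At a good node, $J$ lies in one cell, so $\gamma=0$ on $J$. By the choice of $y$, this forces $G<s$ on $J$. Hence $b'<s$ on $J$.

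*Claim.* At a good node, either a product of at most $2L+2$ words leads from $u_1$ to a position at or after $y$ with cost at most $\Theta$, or the node has a good child.

For a position $x$, let $\ell(x)$ be the least level $\ell$ with $\Delta_\ell(x)>\theta_\ell$. It exists, because a product of $2^L>n$ advancing letters has no occurrence. Start at $x=u_1$ and repeat the following, with $\ell=\ell(x)$. Throughout, $x\in J$ and $\kappa(x)\le\tau$, so $x\in U$.

- If $\ell=0$, stop. By (A3), some candidate $\omega$ of level $0$ has $\omega(x)=0$.
- Otherwise, some $\omega_1\in\mathcal D_{\ell-1}$ occurs at a pair $(x,x')$ with cost at most $\theta_{\ell-1}$.
  - If $x'\ge y$, the first alternative of the claim holds.
  - If $x'<y$ and $\ell(x')\ge\ell$, then some $\omega_2\in\mathcal D_{\ell-1}$ has $\omega_2(x')\le\theta_{\ell-1}$. Stop at $x$, with $\omega=\omega_1\omega_2$.
  - In the remaining case, move to $x'$.

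Each move decreases $\ell(x)$, so there are at most $L$ moves. When we stop, we have $\omega(x)\le\theta_{\ell-1}$ and $\Delta_\ell(x)>\theta_\ell$. Therefore $g_\omega(x)=\beta-e(x)$.

Suppose that $e(x)\ge s$. Since $b(x)<s$, a route of cost at most $\Theta$ starts at $x$ and spans a position with $b\ge s$. That position is not in $J$, so the route ends at or after $y$. A route has at most $L+2$ words, so the first alternative holds.

Suppose instead that $e(x)<s$. Then $g_\omega(x)>\beta-s$ and $b'[u_1,x]<s\le\beta'$, so $p_\omega(u_1)=0$. Hence the minimum that defines $m(u_1)$ is attained by a candidate $\omega^*$, and $\gamma_{\omega^*}(u_1)=0$. The child of $\omega^*$ has $u_1$ in its region, and it is good. This proves the claim.

Since the tree is finite, the first alternative holds at some good node. In that product, consider the first letter that ends at or after $y$. The part before this letter lies in $J$, and it is a product of at most $3L+1$ words of the node, each of cost at most $\Theta$. By (4.1), each of them is a hop of cost zero. The letter itself starts before $y$ and has cost at most $\Theta$. By (A5), at most $H$ shifted old hops lead from its start to $y$ at cost zero. In total we use at most $2H+3L+1\le H_1$ hops. ∎

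**Running time.** A node takes $\tilde O(|U|K^2)$ expected time, plus $\tilde O(1)$ time for each entry in the letter lists of $U$ and for each state in a child region. The details follow.

*Step 1.* For each letter of $\mathcal D_0$ and each threshold, we query the implicit table at every state of $U$. This gives an explicit table of the occurrences that stay inside a cell of the region. Lemma 2.3 then gives such *confined* tables for the at most $K^2$ candidates of each further level.

*Step 2.* For $x\in U$ and $t\le\Theta$, let $F(x,t)$ be the farthest end of a route from $x$ of cost at most $t$ in which only the last letter may leave the cell. We compute $F$ by admitting the levels in increasing order, using range maximum queries over the confined tables. A route that leaves the cell can be cut after the first letter that does so. Therefore
$$e(x)=\max\Big(b(x),\ \max_t\ \min\big(b[x,F(x,t)],\ \Theta-t\big)\Big).$$
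If $e(x)=\beta$, all strengths at $x$ are zero. Otherwise they depend only on costs up to $\theta_L$. By Lemma 4.1, the letter lists and the confined tables give these costs exactly.

*Step 3.* Each attempt in Lemma 4.2 is a scan over the positive strengths.

*Step 4.* For each $t<s$, split the cells of the region into maximal intervals on which $b'\le\beta'+t$. For each such interval, list the candidates that reach strength $\beta-s-t$ in it, sorted by $\xi_\omega$. For $u$ in the interval, these are exactly the candidates with $p_\omega(u)\le t$. Candidates with $p_\omega(u)=s$ do not affect $m(u)$, and their children do not contain $u$. So the heads of the $s$ lists of $u$ determine $m(u)$, and scanning the lists from their heads reports the children that contain $u$.

### 4.3. The result

**Lemma 4.5.** *In $\tilde O(NK^2+S)$ expected time one can compute a stable function $\kappa_1$ and a family of $\rho$-sound hops of range $\tau_1$ with the following properties.*

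1. *We have $\kappa_1=0$ at the first and last positions, and $O(L^3N/K)$ positions have $\kappa_1<\tau_1$.*
2. *The conclusion of Lemma 4.4 holds.*
3. *The hops satisfy (A5) with depth $H_1$, and their tables have total size at most $S+\tilde O(NK)$.*

*Proof.* Apart from the four end positions, a position with $\kappa_1<\tau_1$ has $\gamma<\tau_1$ and $G>0$ at some node. Since $e\ge b$, it lies in the region of that node. By Lemmas 4.1 and 4.2, a node contributes $O(L^2|U|/K)$ such positions. By Lemma 4.3, the expected total size of the regions is $O(LN)$. This gives (1) and the time bound in expectation.

An occurrence of the hop (4.1) has $b[u,v]<s+\tau_1\le\beta$ and $\gamma(u)<\tau_1$. So it lies inside a cell of the region, and its tables are obtained by trimming the confined tables. This gives the size bound in expectation.

Suppose that such an occurrence has cost $t$, and let $y\in[u,v]$. Choose a letter of the occurrence whose span contains $y$. The part before this letter consists of at most $L$ words of the node, and each is a hop of cost at most $t$. By (A5), at most $H$ shifted old hops of cost at most $t$ then lead to $y$. The old hops retain (A5), because all of them are shifted by the same amount.

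Finally, we restart the construction if a variable $\xi_\omega$ is too large, or if the time or one of the sizes exceeds a large constant times its bound. An attempt draws polynomially many variables, and each exceeds $s/2$ with probability $e^{-cL/4}$. Together with Markov's inequality, this shows that an attempt succeeds with probability at least $1/2$. ∎

## 5. Contracting chains into letters

We now turn the output of Lemma 4.5 into an alphabet of range $\tau_2$. We assume that $\tau_1\ge c\,\tau_2H_1^2L$, and we set $T=\lfloor\tau_1/4\rfloor$. A state may start very many chains, so we have to choose among them in a stable way.

### 5.1. The construction

A *label* is a sequence $\sigma=(h_1,\dots,h_{H_1})$ in which $h_1$ is an advancing hop and every other entry is a hop or a blank. Let $\sigma(u,v)$ be the maximum of $\kappa_1(v)$ and the least cost of a chain from $u$ to $v$ for the non-blank entries. This is an advancing, $\rho$-sound pattern of range $\tau_1$.

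For each index $i$ and each possible entry $h$, draw an independent exponential variable $\xi_{i,h}$ of rate $1/(2\tau_2H_1)$. Restart if one of them exceeds $T/H_1$, which is unlikely for large $c$. Let $\xi(\sigma)=\sum_i\xi_{i,h_i}$, so that $\xi(\sigma)\le T$. Define the stable function
$$\mu(u)=\min_\sigma\big(\sigma(u)-\xi(\sigma)\big).$$

The new state cost is $\kappa_2=[\kappa_1-T]_{2\tau_2}$. Each hop $h$ is replaced by $[h-T]_{\tau_2}$. For each label $\sigma$ and each $t\in\{0,\dots,T\}$ there is a letter
$$a_{\sigma,t}(u,v)=\Big[\max\big(\sigma(u,v)-t,\ \ \lceil t-\xi(\sigma)-\mu(u)\rceil,\ \ \kappa_1(u)-T-\tau_2\big)\Big]_{\tau_2}.$$
Letters without occurrences are discarded.

### 5.2. Analysis

**Lemma 5.1.** *This is an alphabet of range $\tau_2$ and depth $2H_1$, and all its states satisfy $\kappa_1<\tau_1$.*

*Proof.* The letters are stable. For $j<\tau_2$, the relation $\{a_{\sigma,t}\le j\}$ is the relation $\{\sigma\le t+j\}$ with restricted starts. So the letters are $\rho$-sound patterns. A state has $\kappa_1<T+2\tau_2\le\tau_1$, and (A1) follows.

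Consider an occurrence $(u,v)$ of cost $j$. It has $u<v$. The third term gives $\kappa_1(u)<T+2\tau_2$, so $u$ is a state. The first term gives $\kappa_1(v)\le T+j$, so $\kappa_2(v)\le j$. This is (A2).

The occurrence is witnessed by a chain whose cost after the shift is at most $j$, which is (A4). Every $y\in[u,v]$ lies in the span of some hop of this chain. Applying Lemma 4.5(3) to that hop gives (A5) with depth $2H_1$. The hops themselves retain (A5) under the common shift.

For (A3), suppose that $u$ is not a last position and $\kappa_2(u)\le\tau_2$. By Lemma 4.4, some label has value zero at $u$, so $\mu(u)\le0$. Let $\sigma$ attain $\mu(u)$, and let $t=\sigma(u)$. Then $t\le\xi(\sigma)\le T$, and $a_{\sigma,t}(u)=0$. ∎

**Lemma 5.2.** *The alphabet of Lemma 5.1 can be computed in $\tilde O(n+S)$ expected time, where $S$ is the total size of the hop tables. This size does not increase.*

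*Proof.* Fix a threshold $t<\tau_1$. The relation $\{\sigma\le t\}$ is a composition of Monge relations, one for each entry of $\sigma$, followed by the identity on $\{\kappa_1\le t\}$. The first entry contributes $\{h_1\le t\}$. A later hop contributes $\{v\le u+1\}$ followed by $\{h_i\le t\}$. A blank contributes the identity. Denote the relation of entry $h$ at index $i$ by $R_{i,h}$. The tables of all these relations have total size $\tilde O(n+S)$.

*The lists.* A suffix $(h_i,\dots,h_{H_1})$ of a label is *feasible* at $x$ if $x$ is a start of the corresponding part of the composition. Let $\Lambda_i(x,t)$ be the set of feasible suffixes whose $\xi$-sum is within $2\tau_2$ of the largest $\xi$-sum of a feasible suffix. By Lemma 2.5, its expected size is at most $e$. The lists have the following property.

> $(\ast)$ Suppose that $h\sigma'\in\Lambda_i(x,t)$, that $(x,y)\in R_{i,h}$, and that $\sigma'$ is feasible at $y$. Then $\sigma'\in\Lambda_{i+1}(y,t)$.

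Otherwise, replacing $\sigma'$ by the best suffix at $y$ would gain more than $2\tau_2$.

We compute the lists for decreasing $i$, starting with the empty suffix. For each entry $h$, sweep over the starts $x$ of $R_{i,h}$. The window $E\cap[\mathrm{lo}(x),\mathrm{hi}(x)]$ moves monotonically. We keep the suffixes listed at its elements in a search tree, ordered by their $\xi$-sums. One sweep for each $h$ determines the best sum at every $x$. A second sweep reports the suffixes within $2\tau_2$ of it, and by $(\ast)$ none is missed. A suffix is stored as its first entry and a pointer to the rest. The expected time is $\tilde O(n+S)$.

*The tables.* For every listed suffix $h\sigma'$, we store a table of its relation, restricted to the starts at which it is listed. By $(\ast)$, this relation is the composition of $R_{i,h}$, restricted to those starts, with the stored relation of $\sigma'$.

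We follow the proof of Lemma 2.3, but we do not write out the set (2.1). We store only its intervals and a pointer to the set of $\sigma'$. For fixed $i$ and $h$, the sets $Y$ of all suffixes $\sigma'$ are read off together from the lists $\Lambda_{i+1}(y,t)$, where $y$ ranges over the set $E$ of $R_{i,h}$. So the expected time is again $\tilde O(n+S)$. A membership test takes $O(H_1)$ binary searches.

*The letters.* Let $u$ be a state that is not a last position. Then $\mu(u)\le0$ by Lemma 4.4, so labels with $\sigma(u)=\tau_1$ do not attain $\mu(u)$. Therefore
$$\mu(u)=\min_{t<\tau_1}\big(t-\max\{\xi(\sigma):\sigma(u)\le t\}\big),$$
which the lists provide.

Suppose that $a_{\sigma,t}(u)\le j<\tau_2$, and let $t^*=t+j$. Then $\sigma(u)\le t^*$, and
$$\xi(\sigma)\ \ge\ t^*-\mu(u)-2j\ \ge\ \max\{\xi(\sigma'):\sigma'(u)\le t^*\}-2\tau_2 .$$
So $\sigma\in\Lambda_1(u,t^*)$. Hence the letters at $u$ can be enumerated from the lists, and their expected number is $O(\tau_1\tau_2)$. The table of $a_{\sigma,t}$ at threshold $j$ is the stored table of $\sigma$ at threshold $t^*$, with the two conditions on $u$ checked at query time.

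As before, restarting turns the expected size bounds into guaranteed ones. ∎

## 6. The decision procedure

**Theorem 6.1.** *Let $P$ and $Q$ be walks of total length $n$, and let $\varepsilon\in[1/\log n,1/2]$. For some $\alpha=(\log n)^{O(\log(1/\varepsilon))}$, one can correctly output either "$d_D(P,Q)>1$" or "$d_D(P,Q)\le\alpha$" in $n^{1+\varepsilon}\alpha^{O(1)}$ expected time.*

*Proof.* Let $C$ be the constant in Lemma 4.5(1), and let $W=\max\big(n^\varepsilon,(CL^3)^4\big)$. Note that $W\le\sqrt n$.

*The rounds.* Start with the alphabet of Lemma 3.2 and the bound $N=n$. While $N>\sqrt n$, set
$$K=\Big\lceil\sqrt{nW/N}\,\Big\rceil$$
and apply Lemmas 4.5 and 5.2, rounding $N$ up to an integer. Since $K\ge\sqrt W$, we have $CL^3\le\sqrt K$. After enlarging $C$ to absorb the rounding, the new alphabet has at most $N/\sqrt K$ states, and we take this as the new value of $N$.

The ratio $nW/N$ starts at $W\ge n^\varepsilon$, and each round raises it at least to the power $5/4$. So there are at most $k=\lceil\log_{5/4}(1/\varepsilon)\rceil$ rounds. Each round adds $\tilde O(nW)$ to $S$ and takes $\tilde O(nW)$ expected time.

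*The ranges.* A round turns the depth $H$ into $4H+8L$. So all depths are $O(4^kL)$, which is $L^{O(1)}$ since $1/\varepsilon\le L$. The requirements of Sections 4 and 5 are therefore met if the range drops by a fixed power of $L$ in each round. Thus some $\tau_0=L^{O(k)}$ leaves a final range of at least $2$. The soundness radius $\rho=O(\tau_0)$ never changes.

*The final test.* Start at the first position of $P$, and repeatedly follow a letter of cost zero. By (A1)–(A3), this reaches the last position of $P$ after at most $N\le\sqrt n$ letters $a_1,\dots,a_j$.

We test whether the product $a_1\cdots a_j$ has cost at most $1$ on the whole of $Q$. To this end, we propagate the set of reachable states through the tables at threshold $1$. This takes $\tilde O(N)$ time per letter, and $\tilde O(n)$ time overall.

If $d_D(P,Q)\le1$, the test succeeds, because the product is stable. If the test succeeds, then both walks are occurrences of one $\rho$-sound pattern, so $d_D(P,Q)\le2\rho$. We set $\alpha=2\rho$. ∎

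## 7. From curves to walks

Now $P$ and $Q$ are curves in $\mathbb R^d$ with $n$ vertices in total. By scaling, it suffices to consider the threshold $1$. The walks constructed below have length at most $n^2$. Let $\alpha$ be an integer bound on the factor of Theorem 6.1 for this length. Since $\mathbb M$ can be rescaled, that theorem also applies with any threshold $\delta$ to sequences whose steps have length at most $\delta$.

### 7.1. The discrete distance

**Lemma 7.1.** *One can correctly output "$d_D(P,Q)>1$" or "$d_D(P,Q)=O(\alpha)$" in $n^{1+\varepsilon}\alpha^{O(1)}$ expected time.*

*Proof.* Let $A=2\alpha+1$. For consecutive vertices $p$ and $q$, let $h=A-\min(A,\|p-q\|)$, and consider the path
$$(p,A)\to(p,h)\to(q,h)\to(q,A).$$
Divide each of its three parts into $A$ equal steps. Each step has length at most one, because the middle part has length zero in $\mathbb M$ when $h=0$. Concatenating these paths gives two walks, to which we apply Theorem 6.1 with threshold $2$.

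Suppose that $P$ and $Q$ have a coupling of width at most $1$. When both indices advance, we couple the two paths step by step. The locations differ by at most $1$ and the heights by at most $2$. When only one index advances, from $p$ to $q$, both points are within distance $1$ of some vertex $p'$. Then $\|p-q\|\le2$, and the whole path is within distance $2$ of $(p',A)$. So the walks have distance at most $2$.

Conversely, suppose that the walks have a coupling of width at most $2\alpha<A$. Assign the points of the third part of each path to $q$, and its other points to $p$. A point of positive height has its location within distance $A$ of its assigned vertex.

A point coupled to a lifted vertex $(p,A)$ has positive height, and its location is within $2\alpha$ of $p$. Keep only the coupled pairs that contain a lifted vertex, and replace each point by its assigned vertex. Between two consecutive kept pairs, each vertex index advances by at most one. Omitting repetitions, we obtain a coupling of $P$ and $Q$ of width at most $2A$. ∎

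### 7.2. The continuous distance

We cannot subdivide long edges into unit steps. Instead we give them height zero for most of their length, so that they become short in $\mathbb M$. The height must vary stably, and it must be large wherever the curve bends.

**The height function.** In this section, positions are curve parameters. Let $A=5\alpha+4$. Let $\mathrm{str}(u,v)$ be the least Fréchet distance between the subcurve $X[u,v]$ and a segment. This value does not increase when we pass to a subcurve.

Choose a unit vector $z$, and let $\pi(x)=\langle z,X(x)\rangle$. For each edge $f$ of positive length, let $c_f$ be the absolute cosine of its angle with $z$. We require that
$$\sum_f1/c_f=O(n\log n).$$
For a random $z$, we have $\Pr[c_f\le\eta]=O(\eta)$. So all $c_f$ are at least $n^{-2}$ with probability $1-O(1/n)$, and $\min(1/c_f,n^2)$ has expectation $O(\log n)$. A suitable $z$ is therefore found after $O(1)$ expected attempts.

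Round the values of $\pi$ at the vertices of both curves to the nearest integers. Store the distinct results in a balanced binary search tree. A node $\nu$ has a key $k_\nu$ and an open interval $I_\nu\ni k_\nu$, whose ends are keys of ancestors or $\pm\infty$. Define
$$\mathrm{in}_\nu(x)=\max\big(0,\ A-\mathrm{dist}(\pi(x),I_\nu)\big),$$
$$\mathrm{bend}_\nu(x)=\min_{u\le x\le v}\ \max\big(\mathrm{str}(u,v),\ \mathrm{in}_\nu(u),\ \mathrm{in}_\nu(v)\big),$$
$$\psi(x)=\Big[\max_\nu\ \min\big(A+1-|\pi(x)-k_\nu|,\ \mathrm{bend}_\nu(x)\big)\Big]_A .$$
Thus $\mathrm{bend}_\nu(x)$ is small if $x$ lies on a nearly straight subcurve whose two ends are well outside the slab of $I_\nu$.

**Lemma 7.2.**

1. *The function $\psi$ is $1$-Lipschitz in arc length. It differs by at most one at positions matched by a matching of width at most one.*
2. *We have $\psi=A$ at the endpoints of the curves.*
3. *If $\psi<A$ on $[x_1,x_2]$, then $\mathrm{str}(x_1,x_2)\le A$.*
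4. *On each edge $f$, the function $\psi$ vanishes outside $O(\log n)$ subsegments of length $O(A/c_f)$, which can be found in $O(\log n)$ time.*
5. *After $\tilde O(n)$ preprocessing, $\psi$ can be evaluated with additive error at most $1$ in $\tilde O(1)$ time.*

*Proof.* (1) A matching of width at most one maps a triple $u\le x\le v$ to a triple of the other curve, and it changes every term by at most one. If $x$ moves along its curve past $u$ or $v$, we move that endpoint along with it. Every term then grows by at most the arc length travelled.

(2) Let $x$ be an endpoint, and let $\nu$ be the highest node whose key is within $1$ of $\pi(x)$. Then $\pi(x)\in I_\nu$. One of $u$ and $v$ must equal $x$, so $\mathrm{bend}_\nu(x)=A$.

(3) If the subcurve contains no vertex, it is a segment. Otherwise let $[a_1,a_2]$ be its image under $\pi$. Some key lies in $[a_1-1,a_2+1]$. Let $\nu$ be the highest node with such a key. Then $[a_1,a_2]\subseteq I_\nu$, and some $x\in[x_1,x_2]$ has $|\pi(x)-k_\nu|\le1$.

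Since $\psi(x)<A$, we have $\mathrm{bend}_\nu(x)<A$. The witnesses $u\le x\le v$ project outside $I_\nu$, so $u<x_1$ and $v>x_2$. Hence $\mathrm{str}(x_1,x_2)\le\mathrm{str}(u,v)<A$.

(4) Suppose that $\nu$ makes $\psi$ positive at a point $x$ of the edge. Taking $u$ and $v$ to be the ends of the edge shows that one of them has a projection $a$ with $\mathrm{dist}(a,I_\nu)<A$. So either $k_\nu\in[a-A,a+A]$, or $I_\nu$ contains $a-A$ or $a+A$. The nodes of the second kind lie on two search paths for each end of the edge. Since $|\pi(x)-k_\nu|<A+1$, the value $\pi(x)$ lies in one of $O(\log n)$ intervals of length $O(A)$.

(5) The keys are distinct integers, so only $O(A)$ nodes matter for a given $x$. Fix one of them. For each multiple $t$ of $1/2$ in $[0,A]$, find the nearest positions $u_t\le x\le v_t$ with $\mathrm{in}_\nu\le t$, if they exist. This takes $O(\log n)$ time, using a tree of minima and maxima of $\pi$ along the curve. The value $\min_t\max(t,\mathrm{str}(u_t,v_t))$ is within $1/2$ of $\mathrm{bend}_\nu(x)$.

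It remains to estimate $\min(A,\mathrm{str}(u,v))$ within $1/2$. Take a grid whose cells have diameter $1/4$. Try all $A^{O(d)}$ segments that join a grid point within $A+1$ of $X(u)$ to a grid point within $A+1$ of $X(v)$. For each of them, query Data-Structure 2.6 with $\eta=1/(8A)$. ∎

**Lemma 7.3.** *One can correctly output "$d_F(P,Q)>1$" or "$d_F(P,Q)=O(\alpha)$" in $n^{1+\varepsilon}\alpha^{O(1)}$ expected time.*

*Proof.* Take as *samples* all vertices, together with points at spacing at most one along the subsegments of Lemma 7.2(4), including their ends. There are $O(nA\log^2n)$ samples. Between two consecutive samples, either the arc length is at most one, or $\psi$ vanishes throughout. So the lift $(X(x),\psi(x))$ of any position is within distance one of the lift of the preceding sample.

Replace $\psi$ at each sample by a nonnegative estimate $\tilde\psi$ with error at most one. We obtain two sequences in $\mathbb M$ with steps of length at most $3$, and we apply Theorem 6.1 with threshold $5$.

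Suppose that $d_F(P,Q)\le1$. By Lemma 7.2(1), the lifts of matched positions are within distance one. Rounding both positions down to samples, and passing to $\tilde\psi$, moves each point by at most $2$. So the two sequences have distance at most $5$.

Conversely, suppose that the sequences have a coupling of width at most $5\alpha$. Call a coupled pair *high* if one of its two heights exceeds $5\alpha$. The two locations of a high pair are within distance $5\alpha$. By Lemma 7.2(2), the first and last pairs are high.

Consider two consecutive high pairs, and the subcurve of $P$ between them. Every sample strictly inside it has $\psi\le5\alpha+1=A-3$. So $\psi\le A-2$ at every point whose arc distance from both ends exceeds one. By Lemma 7.2(3), the subcurve is within Fréchet distance $A+1$ of a segment. The same holds for the subcurve of $Q$.

Corresponding endpoints of these two segments are within distance $5\alpha+2(A+1)$, and hence so are the segments. So the two subcurves have Fréchet distance at most $5\alpha+4(A+1)$. Concatenating these matchings gives $d_F(P,Q)=O(\alpha)$. ∎

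### 7.3. The result

**Theorem 7.4.** *Let $P$ and $Q$ be polygonal curves in $\mathbb R^d$ with $n$ vertices in total, where $d$ is fixed, and let $\varepsilon\in[1/\log n,1/2]$. In $n^{1+\varepsilon}(\log n)^{O(\log(1/\varepsilon))}$ expected time one can compute a value $\hat\delta$ with*
$$d_F(P,Q)\ \le\ \hat\delta\ \le\ (\log n)^{O(\log(1/\varepsilon))}\cdot d_F(P,Q).$$
*In particular, a $2^{O((\log\log n)^2)}$-approximation can be computed in $n\cdot2^{O((\log\log n)^2)}$ expected time. The same holds for the discrete Fréchet distance.*

*Proof.* An $O(n)$-approximation can be computed in $O(n\log n)$ time, by [CF21] for the continuous distance and by [BM16] for the discrete one. Unless the distance is zero, this gives a lower bound $\delta_0>0$ such that the distance is $O(n\delta_0)$.

Run Lemma 7.3, or Lemma 7.1, with the thresholds $\delta_0,2\delta_0,4\delta_0,\dots$. Stop at the first threshold $\delta$ for which it reports an upper bound. This happens after $O(\log n)$ calls. The distance is at least $\delta/2$, and the reported bound is $O(\alpha\delta)$, so we return that bound. The special case is $\varepsilon=1/\log n$. ∎

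## 8. Conclusions

A quasi-polylogarithmic overhead over linear time is enough for a quasi-polylogarithmic approximation of the Fréchet distance, with no assumption on the curves.

We do not obtain a polylogarithmic factor in $n\log^{O(1)}n$ time. The obstacle is that the polylogarithmic losses of the $O(\log\log n)$ rounds multiply, and it would be interesting to make them add. Two further questions are whether the algorithm can be derandomized, and whether time $O(n^{1+\varepsilon})$ allows a constant factor that is polynomial in $1/\varepsilon$.
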